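\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\mb}{\mathbf}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title[Characteristic cycles of orthogonal and symplectic orbits]
{A formula for the characteristic cycles of orthogonal and symplectic orbits}
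\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the microlocal multiplicities of all $O_n$-orbits and
$Sp_n$-orbits on the flag variety of $GL_n$ as finite sums of determinants
indexed by trees. The formula gives the characteristic cycles of all
irreducible Harish-Chandra modules for $GL_n(\R)$ and $GL_n({\mathbb H})$,
and the ABV-packets of all Langlands parameters of $p$-adic symplectic, odd
orthogonal and unitary groups. Schubert varieties of type $A$ are a special
case.
\end{abstract}
\maketitle

Let $K$ be the orthogonal or symplectic subgroup of $GL_n(\C)$. It has
finitely many orbits on the flag variety, indexed by involutions. The
characteristic cycle $CC(\mb P)$ of a $K$-equivariant perverse sheaf is a
combination of the conormal varieties $\Lambda_y$ of these orbits. The
stalks of a simple $\mb P$ are given by the algorithm of Lusztig and Vogan
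\cite{LV}. To pass from stalks to $CC(\mb P)$ one needs a second matrix: the
multiplicity $m(y,w)$ of $\Lambda_y$ in the cycle of the constant perverse
sheaf on the orbit $w$, extended by zero. Up to signs, this is the inverse
of the matrix of local Euler obstructions.

The problem of finding such multiplicities goes back to Kazhdan and Lusztig
\cite{KL}, who expected Schubert varieties of type $A$ to have irreducible
characteristic varieties. Kashiwara and Saito \cite{KSa} found a
counterexample. Braden \cite{Br} explained it by a monodromy criterion, and
pointed out that the criterion neither computes multiplicities nor excludes
components. Complete answers are known in low rank and for special families
\cite{Ta,BFL,BF,EM,GJL}. Multiplicities of the same kind define the
ABV-packets of real and $p$-adic groups \cite{ABV,V2,CFMMX}, where the
Kashiwara--Saito singularity appears again \cite{CFK}; see \cite{CO,CH} for
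recent work on the packets of Arthur parameters. We know of no published
formula for arbitrary orbits or parameters.

Our main result (Theorem \ref{mainthm}, with Corollary \ref{maincor}) is a
formula for $m(y,w)$, valid for all $n$, $y$ and $w$. It is a finite sum
over partitions and labelled trees. Each term is found by solving an explicit
system of linear equations with integer coefficients. The formula covers
both families of Schubert varieties studied in \cite{Br}
(Section \ref{schubert}), and the varieties of Langlands parameters of the
$p$-adic groups named above (Theorem \ref{padic}). It does not cover full
flag varieties outside type $A$, or $K=GL_p\times GL_q$. It gives the ranks
of the Morse local systems, but not their monodromy.

The proof regards a conormal vector as the polar part of a meromorphic
matrix. Suitable minors of this matrix define a slice transverse to
$\Lambda_y$, and $m(y,w)$ becomes the number of ways to place the zeros of
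the minors. That number is then computed tropically. Several ideas are
borrowed. The path matrices come from geometric RSK \cite{NY}, and the
description of a Lagrangian by loops with generic coordinates is modelled on
Kamnitzer's work \cite{Ka}. The count is analogous to those of Keel and Yu
\cite{KY} for cluster varieties. Sums over partitions and trees of a similar
shape occur in \cite{GPS} and \cite{AB}. The results of these papers are not
used in the proofs.

\section{Conormal vectors as polar parts}\label{polar}

Let $n\ge3$. Let $V$ be the space of symmetric complex $n\times n$ matrices
or, for $n$ even, of skew-symmetric ones. Put $N=\dim V$, and let $V^\circ$
be the set of invertible elements. The upper triangular group $B$ acts by
$g\mapsto b^Tgb$. Since $V^\circ=K\backslash GL_n$, the $B$-orbits on
$V^\circ$ correspond to the $K$-orbits on the flag variety, with the same
normal slices.

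The orbits $S_w\subset V^\circ$ are indexed by the involutions $w$ of
$\{1,\dots,n\}$, without fixed points in the skew case \cite{RS}. A matrix
lies in $S_w$ exactly when each upper left $k\times l$ corner has rank
\[r_w(k,l)=\#\{i\le k\mid w(i)\le l\}.\]
Let $\Lambda_w$ be the closure of $T^*_{S_w}V^\circ$.

\begin{defn}
A \emph{cell} is a pair $c=(k,l)$ with $1\le k\le l\le n$, and with $k<l$ in
the skew case. Let $\cC$ be the set of the $N$ cells. In the skew case the
cells $(k,k+1)$ are called \emph{Pfaffian}. Put $c^+=(k+2,k+3)$ if $c$ is
Pfaffian, and $c^+=(k+1,l+1)$ otherwise. Call $c$ \emph{inner} if $c^+$ is a
cell. For inner $c$, define $\nu_c\in\Z^\cC$ by
\[\nu_c=[c]+[c^+]-\begin{cases}
[k,k+1]& l=k,\\
[k,k+2]+2[k+1,k+1]& l=k+1,\text{ symmetric case},\\
[k,k+2]+[k+1,k+3]& l=k+1,\text{ skew case},\\
[k,l+1]+[k+1,l]& l\ge k+2,
\end{cases}\]
where brackets denote basis vectors. For inner $c,c'$ put
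\[\beta_{cc'}=\nu_{c'}(c^+)-\nu_{c'}(c).\]
\end{defn}

Let $\delta_c=2$ for off-diagonal cells in the symmetric case, and
$\delta_c=1$ otherwise. By inspection, $(\delta_c\beta_{cc'})$ is
skew-symmetric. Put $r_w(c)=\frac12r_w(k+1,k+1)$ if $c$ is Pfaffian, and
$r_w(c)=r_w(k,l)$ otherwise. If $c$ is not inner then $r_w(c)$ does not
depend on $w$, and
\begin{equation}\label{sumN}
\sum_{c\text{ not inner}}r_w(c)=N.
\end{equation}

Take a variable $t_c$ for each cell. Extend these to a square array by
$t_{lk}=t_{kl}$, except that in the skew case we put $t_{kk}=(-1)^{k-1}$ and
$t_{k+1,k}=(-1)^kt_{k,k+1}$. A \emph{path} in the array has steps
$(k,l)\to(k-1,l)$ and $(k,l)\to(k,l+1)$. Its weight is the product of the
entries it visits. Let $H(t)$ be the matrix whose $(i,j)$ entry is the total
weight of the paths from $(i,1)$ to $(1,j)$.

Let $A_{kl}$ be the largest minor with consecutive rows and columns whose
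lower right entry is $(k,l)$, and put $A_{0l}=A_{k0}=1$. We use two
consequences of the Lindstr\"om--Gessel--Viennot lemma, valid for an
arbitrary square array. Every minor of the $k\times l$ corner of $H(t)$ is a
polynomial in the $t_{ij}$ with $i\le k$, $j\le l$, of degree at most one in
each. Moreover
\begin{equation}\label{LGV}
A_{kl}=\prod_{i\le k,\ j\le l}t_{ij},\qquad\text{so that}\qquad
t_{kl}=\frac{A_{kl}A_{k-1,l-1}}{A_{k-1,l}A_{k,l-1}}.
\end{equation}

In the symmetric case $H(t)$ lies in $\cA=V$. In the skew case it lies in
$\cA=E_{11}+V$. To see this, let $v(k,l)$ be the vector whose $j$th entry is
the total weight of the paths from $(k,l)$ to $(1,j)$. Let $v(0,l)$ be the
$l$th basis vector, let $v(k,n+1)=0$, and put $v_k=v(k,k+1)$. Each path
meets the diagonal once, so
\begin{equation}\label{skew}
H(t)=\sum_{k=1}^n(v_{k-1}-v_k)(v_{k-1}+v_k)^T
=E_{11}+\sum_k v_{k-1}\wedge v_k.
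\end{equation}

In the skew case put $\pi_k=\prod_{i<j\le k}t_{ij}$. Then $A_{kk}=\pi_k^2$
and $A_{k,k+1}=\pi_k\pi_{k+1}$. For a cell $c=(k,l)$, let $a_c=\pi_{k+1}$ if
$c$ is Pfaffian, and $a_c=A_{kl}$ otherwise. The $a_c$ and the $t_c$ are
related by an invertible monomial substitution. By \eqref{LGV}, for inner
$c$ the exponent of $a_c$ in $t_e$ is $\nu_c(e)$.

\begin{lemma}\label{chart}
\begin{enumerate}
\item[(a)] The map $t\mapsto H(t)$ is birational onto $\cA$, the $a_c$ are
polynomials on $\cA$, and
$\det(a_c\,\partial H_e/\partial a_c)_{e,c\in\cC}
=\pm\prod_{c\text{ not inner}}a_c$.
\item[(b)] Let $c$ be inner. Substitute for the $a_{c'}$ holomorphic germs
at a point $x\in\C$, so that $a_c$ has a simple zero and the others are
units. Then $H$ is holomorphic at $x$ if and only if $(t_{c^+}/t_c)(x)=-1$.
\item[(c)] The $a_c$ with $c$ inner define distinct reduced irreducible
hypersurfaces.
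\end{enumerate}
\end{lemma}

\begin{proof}
(a) The formulas above recover $t$ rationally from $H(t)$, and
$\dim\cA=N$. The rational function $\pi_k$ is a polynomial because its
square is. Order the cells by column and then by row. Then
\begin{equation}\label{tri}
a_c=\pm a_{c^-}H_c+(\text{a polynomial in earlier entries}),
\end{equation}
where $(c^-)^+=c$, and $a_{c^-}=1$ if there is no such cell. For a Pfaffian
cell this holds because $A_{k+1,k+1}$ is quadratic in $H_{k,k+1}$, with
leading coefficient $A_{k-1,k-1}$. So $\det(\partial a_c/\partial H_e)$ is,
up to sign, the product of the inner $a_c$.

(b) Suppose first that $c=(k,l)$ is not Pfaffian. Consider the $2\times2$
block with orders $+1$ at $(k,l)$, $(k+1,l+1)$ and $-1$ at $(k+1,l)$,
$(k,l+1)$. The array of orders of the $t_{ij}$ is this block, plus its
transpose if $k\ne l$. A block contributes negatively to the order of a path
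only if the path visits both of its poles, and then it contributes $-1$.
Group together the paths which differ only in the route between two such
poles. Each such passage gives the group a factor $t_c+t_{c^+}$. So $H$ is
holomorphic if this factor vanishes to second order. Otherwise
$H_{k+1,l+1}$ has a pole, coming from exactly one group.

Now let $c=(k,k+1)$ be Pfaffian. The vectors $v'=v(k,k+2)$ and
$v''=v(k+1,k+3)$ have simple poles. We have
\begin{gather*}
v_k=t_c\,(v(k-1,k+1)+v'),\qquad v_{k+1}=t_{k+1,k+2}\,(v'+v''),\\
v_{k+2}=t_{c^+}(v''+v(k+2,k+4)).
\end{gather*}
The vectors $v(k-1,k+1)$, $v(k+2,k+4)$ and $v_i$ for $i\ne k+1$ are
holomorphic. By \eqref{skew}, $H$ has the same polar part as
$t_{k+1,k+2}(t_c+t_{c^+})\,v'\wedge v''$. The first factor is a unit, and
the $(k+2,k+3)$ entry of $v'\wedge v''$ is a monomial with a double pole.

(c) By (b), for each inner $c$ there is a point of $\cA$ where $a_c$
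vanishes and no other $a_{c'}$ does. Inductively $a_{c^-}$ is $1$ or
irreducible, and in the second case it does not divide $a_c$. So $a_c$ is
irreducible by \eqref{tri}.
\end{proof}

Identify $V^*$ with $V$ by half the trace form, and record a covector $\xi$
at $g\in V^\circ$ by $X=\xi g$. Then
\[T^*V^\circ=\{(g,X)\mid g\in V^\circ,\ gX=X^Tg\}.\]
The covector takes the value $\operatorname{tr}(XY)$ on $Y^Tg+gY$.

Let $e_1,\dots,e_r$ be the cells of the form $(i,w(i))$; we call them the
\emph{arcs} of $w$. For $\mb z=(z_1,\dots,z_r)$, let $Z_w(\mb z)$ be the set
of $(g,X)$ such that $g\in S_w$, the matrix $X$ is upper triangular, and
$X_{ii}=z_j$ whenever $i$ is an end of $e_j$. These conditions prescribe the
restriction of the covector to $S_w$, and they are $B$-invariant. So
$Z_w(0)=T^*_{S_w}V^\circ$, and $Z_w(\mb z)$, if nonempty, is smooth and
irreducible of dimension $N$.

Let $\cW=\cW_-\oplus\cO$ be the Banach algebra of absolutely convergent
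Laurent series on $|z|=1$, split into negative and nonnegative powers. If
the eigenvalues of $X$ lie in the open unit disc, we identify a triple
$(g,X,P)\in T^*V^\circ\times\cA(\cO)$ with
\[H=g(z-X)^{-1}+P\in\cA(\cW).\]
The coefficients of $z^{-1}$ and $z^{-2}$ are $g$ and $gX$. So these $H$ form
a submanifold $\cM$.

Take the $z_j$ in the open unit disc, not necessarily distinct. Let
$t^0_{e_j}=(z-z_j)^{-1}$, and let $t^0_e=1$ for the other cells. Then
$a_c(t^0)=1/q_c$, where $q_c$ is monic of degree $r_w(c)$.

\begin{prop}\label{arcs}
\begin{enumerate}
\item[(a)] Suppose $H\in\cA(\cW)$ extends meromorphically to the disc, with
poles only at the $z_j$. Suppose every $t_e(H)/t^0_e$ is holomorphic and
nonzero at every $z_j$. Then $H\in Z_w(\mb z)\times\cA(\cO)$.
\item[(b)] For $U\in(\cO^\times)^\cC$, let $\Phi_{w,\mb z}(U)$ be the matrix
with $a_c=U_c/q_c$. Then
$\Phi_{w,\mb z}\colon(\cO^\times)^\cC\to Z_w(\mb z)\times\cA(\cO)$ is a local
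isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $F_{kl}$ be the $\cO$-module generated by the columns of the
$k\times l$ corner of $H$, modulo holomorphic vectors. By the Smith normal
form, its length at a point is the largest pole order there of a minor of
the corner, the empty minor included. The minors are multilinear in the
$t_{ij}$, so by \eqref{LGV} this order is attained by $A_{kl}$. Hence
$\dim F_{kl}=r_w(k,l)$. Also $F_{nl}/F_{n,l-1}$ is one-dimensional and
supported at $z_j$, where $l$ is an end of $e_j$.

The columns of $H$ are therefore a basis of $F_{nn}$ over $\C$. In this
basis $z$ acts by an upper triangular matrix $X$ with the required diagonal.
Since $H(z-X)$ is holomorphic, the polar part of $H$ is $g(z-X)^{-1}$ for a
constant matrix $g$. Both $g$ and $gX$ lie in $V$, so $gX=X^Tg$.

For $u\in\C^n$ the polar part of $Hu$ is $\sum_i(X^T)^igu\,z^{-i-1}$. Since
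$X^T$ is lower triangular, its first $k$ entries vanish exactly when those
of $gu$ do. So the $k\times l$ corner of $g$ has rank $\dim F_{kl}$, and
$g\in S_w$.

(b) The map is well defined by (a). Put $q=\prod(z-z_j)$, and take $M$
large. The differential of $\Phi_{w,\mb z}$ sends $(\dot U_c/U_c)$ to its
product with the matrix of Lemma \ref{chart}(a), which has entries in
$q^{-M}\cO$. By \eqref{sumN} its determinant is a unit divided by a
polynomial with $N$ zeros, all in the disc. So the differential is
injective, and its image has codimension $MrN-N$ in $q^{-M}V(\cO)$. The
tangent space of the target contains this image and has the same
codimension.
\end{proof}

\section{Counting small solutions}\label{count}

In this section $I$ is any finite set, whose elements we call colours. Fix
an integer matrix $(\beta_{cc'})$ and positive integers $\delta_c$ such that
$(\delta_c\beta_{cc'})$ is skew-symmetric. Fix integers $d_c\ge0$ and
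$\mu_{cj}$, and distinct numbers $\zeta_1,\dots,\zeta_r$, where $r\ge2$. Put
$z_j=\epsilon\zeta_j$. Given $R\in(\cO^\times)^I$, we look for monic
polynomials $Q_c$ of degrees $d_c$ such that
\begin{equation}\label{bethe}
\prod_j(x-z_j)^{\mu_{cj}}\prod_{c'\ne c}Q_{c'}(x)^{\beta_{cc'}}=R_c(x)
\qquad\text{whenever }Q_c(x)=0.
\end{equation}
A solution is \emph{simple} if $\prod_cQ_c\prod_j(z-z_j)$ has no multiple
root.

Let $\lambda=(\lambda_c)$ consist of a partition of each $d_c$. Number all
the parts $p=1,\dots,\ell$ in any order. Let $p$ have colour $c(p)$ and size
$k_p$. Introduce $r$ further labels $\hat1,\dots,\hat r$, and put
\[b_{pq}=k_q\,\beta_{c(p)c(q)},\qquad b_{p\hat\jmath}=\mu_{c(p)j}.\]

\begin{defn}
A \emph{$\lambda$-tree} is a rooted tree $T$ with leaves
$1,\dots,\ell,\hat1,\dots,\hat r$, of the following shape. One internal
vertex $o$ has $r$ children, and each of the $r$ branches below it contains
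one leaf $\hat\jmath$. The other $\ell$ internal vertices have two children
each. Children are not ordered.

Write $p\wedge q$ for the nearest common ancestor of two leaves. Consider
functions $h$ on the internal vertices, with $h(o)=1$, which satisfy
\begin{equation}\label{linear}
\sum_{q\ne p}b_{pq}\,h(p\wedge q)=s^p\qquad(p=1,\dots,\ell),
\end{equation}
where $q$ runs over the leaves and $s$ is a parameter. Let $M_T$ be the
$\ell\times\ell$ coefficient matrix of this system. We call $T$
\emph{admissible} if
\begin{enumerate}
\item $\det M_T\ne0$;
\item for small $s>0$, the solution $h$ increases strictly away from the
root;
\item for $s=0$, the value of $h$ at the root is positive.
\end{enumerate}
Put $N_\lambda=\sum|\det M_T|$, summed over the admissible trees.
\end{defn}

Put $z_\lambda=\prod_c\prod_kk^{n_{ck}}\,n_{ck}!$, where $\lambda_c$ has
$n_{ck}$ parts equal to $k$. Let
$\operatorname{sgn}\lambda=\prod_p(-1)^{k_p-1}$.

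\begin{thm}\label{countthm}
Let $R^0\in(\cO^\times)^I$, with $R^0(0)$ a general point of $(\C^*)^I$, and
let $\Delta$ be a sufficiently small disc about $0$. There is a
neighbourhood of $R^0$ such that, for each small $\epsilon\ne0$ and a dense
set of $R$ in the neighbourhood, the number of simple solutions of
\eqref{bethe} with all roots in $\Delta$ is
\[\sum_\lambda\frac{\operatorname{sgn}\lambda}{z_\lambda}\,N_\lambda.\]
\end{thm}

Fix $\lambda$, and define
\[u_p=\prod_j(x_p-z_j)^{b_{p\hat\jmath}}\prod_{q\ne p}(x_p-x_q)^{b_{pq}},\]
where now $q$ runs over the parts. Let $\Omega\subset\C^\ell\times\C^*$ be
the set of $(x,\epsilon)$ at which no $x_p$ equals a $z_j$, or an $x_q$ of a
different colour. Since $\beta_{cc}=0$, the $u_p$ are units on $\Omega$. Let
\[\cL\subset\C^\ell\times(\C^*)^\ell\times\C\]
be the closure of their graph, with coordinates $(x,u,\epsilon)$. By
homogeneity, the fibre $\cL_\epsilon$ for $\epsilon\ne0$ is the closure of
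the graph over $\Omega_\epsilon$. Let $F=\{x=0,\ \epsilon=0\}$.

\begin{lemma}\label{trop}
The multiplicity of $F$ in the divisor $\cL_0$ is $N_\lambda$.
\end{lemma}

\begin{proof}
This is a standard tropical calculation; compare \cite{ST}. Take a general
$\gamma\in(\C^*)^\ell$. The multiplicity is the number of solutions of
$u_p=\gamma_p$, in Puiseux series in $\epsilon$, with $\min_p\val x_p>0$.

Perturb the equations to $u_p=\gamma_p\epsilon^{\theta_p}$, with
$\theta\in\Q^\ell$. The multiset of the numbers $\min_p\val x_p$, taken over
all solutions, is continuous in $\theta$. Indeed, take a linear form in $x$
with indeterminate coefficients. Its values at the solutions are the roots
of a polynomial whose coefficients are rational in $u$ and $\epsilon$. For
general $\gamma$ the Newton polygon of this polynomial is continuous in
$\theta$.

Put $\theta_p=s^p$, with $s>0$ small and rational. The valuations of the
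differences of the points $x_p$, $z_j$ define a rooted tree with an
increasing function $h$ satisfying \eqref{linear}. The $z_j$ separate at a
vertex $o$ with $h(o)=1$. The point $\theta$ avoids any given finite set of
proper affine subspaces. So the tree has $\ell$ further internal vertices,
which makes it a $\lambda$-tree, and $\det M_T\ne0$.

Conversely, fix such a pair $(T,h)$. For each binary vertex choose two
leaves which meet there. The $\ell$ corresponding differences are affine
coordinates on $\C^\ell$. To leading order, every other difference is one of
these up to sign, or is some $z_j-z_{j'}$. So the leading coefficients
satisfy a binomial system with exponent matrix $M_T$. It has $|\det M_T|$
solutions, all nondegenerate, and each lifts uniquely by Hensel's lemma.

Finally, the value of $h$ at the root is $\min(1,\min_p\val x_p)$. Letting
$s\to0$ gives the lemma.
\end{proof}

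Lemma \ref{trop} allows an independent constant in each equation. In
\eqref{bethe} all the roots of one colour share one function $R_c$, and we
must show that no solutions are lost through collisions. We use a family of
differential identities.

Let $S$ be a set of parts, and let $c,c'$ run over the colours occurring in
$S$. Given integers $m_c$, put
\[\sigma_{c,i}=\sum_{p\in S,\ c(p)=c}k_px_p^i,\qquad
\kappa_c=m_c+\sum_{c'}\beta_{cc'}\sigma_{c',0},\qquad
G_i=\sum_c\delta_c\kappa_c\sigma_{c,i}.\]
We call $(\sigma_{c,0})_c$ the \emph{content} of $S$. If
$u_p=x_p^{m_{c(p)}}\prod_{q\in S\setminus p}(x_p-x_q)^{b_{pq}}$, then for
$i\ge1$
\begin{equation}\label{forms}
\sum_{p\in S}\delta_{c(p)}k_p\,x_p^i\dlog u_p=\frac{dG_i}{i}
+\sum_{0<j<i}\ \sum_{c,c'}\delta_c\beta_{cc'}\,
\sigma_{c',i-j}\frac{d\sigma_{c,j}}{j}.
\end{equation}
To see this, combine the terms $(p,q)$ and $(q,p)$ by skew-symmetry, and
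expand $(x_p^i-x_q^i)/(x_p-x_q)$.

For a prime divisor $D$ on a normal variety, the \emph{restriction} of a
logarithmic form will mean its image in the fibre of $\Omega^1(\log D)$ at
the generic point of $D$.

\begin{lemma}\label{power}
Let $x_p$, $u_p$, for $p\in S$, be rational functions on a normal variety
which satisfy \eqref{forms}. Suppose the $x_p$ vanish along $D$ and are not
all zero. Let $\rho>0$ be their least order, let $\varpi$ be a local
equation of $D$, and put $\bar x_p=(x_p/\varpi^\rho)|_D$. Assume that:
\begin{enumerate}
\item $\dlog u_p$ restricts to $\omega_{c(p)}+\kappa_{c(p)}\eta$, where the
$\omega_c$ have residue $0$, and the residue of $\eta$ is a rational number
$\le0$;
\item the space $\cK$ of vectors $(f_c)$ over $\C(D)$ with
$\sum\delta_cf_c\omega_c=0$ is zero, or is spanned by the content of $S$.
\end{enumerate}
Then $(\sigma_{c,i}(\bar x))_c\in\cK$ for all $i\ge1$. In particular
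$\cK\ne0$.
\end{lemma}

\begin{proof}
Use induction on $i$. Divide \eqref{forms} by $\varpi^{i\rho}$ and restrict.
The double sum disappears, since by induction the vectors entering it are
multiples of one constant vector, and $(\delta_c\beta_{cc'})$ is
skew-symmetric. What remains is
\[\sum_c\delta_c\sigma_{c,i}(\bar x)\,\omega_c+G_i(\bar x)\,\eta
=\frac{dG_i(\bar x)}{i}+\rho\,G_i(\bar x)\dlog\varpi.\]
Comparing residues gives $G_i(\bar x)=0$, and the first claim follows. The
$k_p$ are positive and some $\bar x_p$ is nonzero, so the
$\sigma_{c,i}(\bar x)$ do not all vanish.
\end{proof}

Let $F'\subset F$ be the subtorus on which $u_p$ depends only on $c(p)$. Let
$\Gamma_R$ be the graph $\{u_p=R_{c(p)}(x_p)\}$. By \emph{almost all} $R$ we
mean almost all small perturbations of a given $R$ by polynomials of a fixed
large degree.

\begin{lemma}\label{nocollision}
\begin{enumerate}
\item[(a)] No component of $\cL_0$ other than $F$ contains $F'$.
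\item[(b)] Fix $\epsilon\ne0$. For almost all $R$, the intersection
$\cL_\epsilon\cap\Gamma_R$ lies over $\Omega_\epsilon$ and is transverse.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $L\ne F$ be such a component. The identities \eqref{forms} hold on
$L$, where $S$ is the set of all parts and $m_c=\sum_j\mu_{cj}$. Indeed, on
$\cL$ we have
\[x_p^i\dlog(x_p-z_j)=\frac{x_p^i-z_j^i}{x_p-z_j}\,d(x_p-z_j)
+z_j^i\dlog(x_p-z_j),\]
and this restricts to $x_p^{i-1}dx_p$ on a divisor over $L$ in the
normalization of $\cL$.

The $x_p$ are not all zero on $L$. In the normalized blow-up of $L$ along
$F'$, take a divisor $D$ which dominates $F'$. Then Lemma \ref{power}
applies with $\eta=0$ and $\cK=0$, a contradiction.

(b) Consider the points of $\cL_\epsilon$, not over $\Omega_\epsilon$, at
which $u_p=u_q$ whenever $x_p=x_q$ and $c(p)=c(q)$. Divide them into
finitely many irreducible locally closed sets $E$, on each of which the
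pattern of coincidences among the $x_p$ and $z_j$ is constant. A
\emph{cluster} is a maximal set $S$ of parts whose $x_p$ agree on $E$. It is
\emph{fixed} if their common position is some $z_j$, and \emph{free}
otherwise. Let $n_S$ be the number of colours in $S$. Passing through a
point of $E$ imposes $\sum n_S$ independent conditions on $R$. So to prove
the first assertion it suffices to show that $\dim E<\sum n_S$.

Take a divisor $D$ dominating $E$, in a normal modification of
$\cL_\epsilon$. For $p\in S$, let $u_p^S$ be the product of those factors of
$u_p$ which involve only points at the position of $S$. It is a unit along
$D$, and its value $\bar u_c^S$ on $D$ depends only on $c=c(p)$. Let $g_S$
be the transcendence degree of the $\bar u^S_c$. The field $\C(E)$ is
generated by these functions and the positions of the free clusters.

If $S$ is fixed, take its position as origin. Lemma \ref{power}, with
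$\eta=0$, gives $g_S\le n_S-1$. If $S$ is free, the same inequality follows
from $\prod_{p\in S}(u^S_p)^{\delta_{c(p)}k_p}=\pm1$. Some cluster is fixed
or has at least two colours. So it remains to show that $g_S\le n_S-2$ when
$S$ is free and $n_S\ge2$.

Suppose instead that $g_S=n_S-1$, and put $\omega_c=\dlog\bar u^S_c$. Then
$\cK$ is spanned by the content of $S$. Take one of the $x_p$, $p\in S$, as
origin. The $u_p^S$ satisfy the hypotheses of Lemma \ref{power}, with
$m_c=0$ and $\eta=0$. Divide $S$ into sets $S_1,S_2,\dots$ according to the
value of $\bar x_p$; there are at least two. By the lemma and the
Vandermonde determinant, the content of $S_i$ is $\gamma_i$ times that of
$S$, for some rational $\gamma_i>0$.

For $p\in S_1$ and $q\in S_i$, $i>1$, the restriction $\eta_i$ of
$\dlog(x_p-x_q)$ depends only on $i$, and has positive residue. So the
functions $u_p^{S_1}=\prod_{q\in S_1\setminus p}(x_p-x_q)^{b_{pq}}$ again
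satisfy the hypotheses of Lemma \ref{power}. The $\omega_c$ are unchanged,
and $\eta$ is replaced by
\[\gamma_1^{-1}\Bigl(\eta-\sum_{i>1}\gamma_i\eta_i\Bigr).\]
The set $S_1$ is smaller than $S$ and still contains all $n_S\ge2$ colours.
So the step can be repeated indefinitely, which is absurd.

For transversality, consider a solution in $\Omega_\epsilon$. Merge the
parts whose $x_p$ coincide, adding their sizes. This gives a solution with
distinct coordinates of the system for a coarser $\lambda$. By Sard's
theorem it is nondegenerate for almost all $R$. Hence the Jacobian of the
functions $\log(u_p/R_{c(p)}(x_p))$ is invertible on the vectors which are
constant on clusters.

A complement is spanned by the vectors supported on a single cluster, with
$\sum k_p\dot x_p=0$. Let $Y_c$ be the left side of \eqref{bethe}, with
$Q_{c'}=\prod_{c(q)=c'}(z-x_q)^{k_q}$. On a cluster of colour $c$ and
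position $x$, the Jacobian multiplies these vectors by
$(\log(Y_c/R_c))'(x)$. The vanishing of this number is one more independent
condition on $R$, so it does not occur for almost all $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{countthm}]
The values $R^0_c(0)$ define a point of $F'$. By Lemma
\ref{nocollision}(a) and Lemma \ref{trop}, near this point the cycle $\cL_0$
equals $N_\lambda F$. It meets $\Gamma_{R^0}$ with multiplicity $N_\lambda$.
By conservation of number and Lemma \ref{nocollision}(b), the system
$u_p=R_{c(p)}(x_p)$ has exactly $N_\lambda$ solutions in
$\Omega_\epsilon\cap\Delta^\ell$. This holds for small $\epsilon$, almost
all $R$ near $R^0$, and all $\lambda$ at once.

Now take the system in which all parts have size one. Choose a set partition
of the variables of each colour, and let $\lambda$ be its type. The
solutions which are constant on the blocks are exactly the solutions of the
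system for $\lambda$. The M\"obius function of the partition lattice is
$\prod(-1)^{k_p-1}(k_p-1)!$, and its sum over the partitions of type
$\lambda$ is $(\operatorname{sgn}\lambda/z_\lambda)\prod d_c!$. M\"obius
inversion therefore counts the solutions with distinct coordinates, and
dividing by $\prod d_c!$ counts the simple solutions of \eqref{bethe}.
\end{proof}

\section{The main result}

We return to the notation of Section \ref{polar}. Characteristic cycles are
normalized to be effective on perverse sheaves. Let $j_w$ be the inclusion
of $S_w$, and write
\[CC\bigl(j_{w!}\Q[\dim S_w]\bigr)=\sum_y m(y,w)\,[\Lambda_y].\]

Given $y$ and $w$, take the inner cells as colours, with $\beta$ and
$\delta$ as in Section \ref{polar}. Put
\[d_c=r_w(c)-r_y(c),\qquad
\mu_{cj}=\begin{cases}1&e_j=c,\\-1&e_j=c^+,\\0&\text{otherwise,}\end{cases}\]
where $e_1,\dots,e_r$ are the arcs of $w$.

\begin{thm}\label{mainthm}
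If some $d_c$ is negative, then $m(y,w)=0$. Otherwise
\[m(y,w)=\sum_\lambda\frac{\operatorname{sgn}\lambda}{z_\lambda}
\sum_T|\det M_T|,\]
where $\lambda$ runs over the tuples of partitions $\lambda_c$ of $d_c$, and
$T$ over the admissible $\lambda$-trees.
\end{thm}

\begin{cor}\label{maincor}
Let $\mb P$ be a perverse sheaf on $V^\circ$, constructible along the
orbits, and let $\chi_w(\mb P)$ be the Euler characteristic of its stalks on
$S_w$. The multiplicity of $[\Lambda_y]$ in $CC(\mb P)$ is
\[\sum_w(-1)^{\dim S_w}\chi_w(\mb P)\,m(y,w).\]
The local Euler obstruction of $\overline{S_w}$ along $S_y$ is
$(-1)^{\dim S_w-\dim S_y}$ times the $(y,w)$ entry of the inverse of the
matrix $m$.
\end{cor}

\begin{proof}
The characteristic cycle depends linearly on the stalk Euler
characteristic. By Kashiwara's index theorem, $[\Lambda_w]$ corresponds to
$(-1)^{\dim S_w}$ times the Euler obstruction of $\overline{S_w}$.
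\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We first write $m(y,w)$ as an intersection number. Ginzburg's theorem
\cite[Theorem 3.2]{Gi} says the following. If $f$ is a regular function on a
smooth variety, $j$ is the inclusion of $\{f\ne0\}$, and $\mb P$ is perverse
on this open set, then
\[CC(j_!\mb P)=CC(j_*\mb P)
=\lim_{\epsilon\to0}\bigl(CC(\mb P)+\epsilon\dlog f\bigr).\]

The ideal of $\overline{S_w}\setminus S_w$ in $\C[\overline{S_w}]$ contains
a $B$-eigenfunction $f$, which has no zeros on $S_w$. Its weight is
$w$-invariant, as one sees from the stabilizer of a monomial matrix in
$S_w$. Let $\zeta_j$ be the common coordinate of the weight at the ends of
$e_j$. The minor with rows $1,\dots,k$ and columns $w(1),\dots,w(k)$ is also
an eigenfunction without zeros on $S_w$, and the weights of these minors
span the $w$-invariant weights over $\Q$. Multiplying $f$ by a monomial in
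them, we may assume that the $\zeta_j$ are distinct. Then $m(y,w)$ is the
multiplicity of $\Lambda_y$ in the limit of $Z_\epsilon=Z_w(\epsilon\zeta)$.

Next we construct a slice. Put $\Phi=\Phi_{y,0}$. For
$U\in(\cO^\times)^\cC$, let $R_c(U)$ be the value of the monomial
$-t_c/t_{c^+}$ at $a=U$. The ratios $t_c/t_{c^+}$ are part of a system of
monomial coordinates, so $U\mapsto R(U)$ is an open map. By Proposition
\ref{arcs}(b), $\Phi$ is open too. So we can choose $U^0$ such that
$R^0=R(U^0)$ satisfies the hypothesis of Theorem \ref{countthm}, and the
polar part of $H^0=\Phi(U^0)$ lies in no $\Lambda_v$ with $v\ne y$.

For $H\in\cM$ near $H^0$, split the logarithm of $z^{r_y(c)}a_c(H)/U^0_c$
according to $\cW=\cW_-\oplus\cO$. This gives a holomorphic map $\Psi$ to
$(\cO^\times)^\cC$, characterized by
\[z^{r_y(c)}a_c(H)\in\exp(\cW_-)\,\Psi_c(H).\]
We have $\Psi\circ\Phi=\mathrm{id}$. By Proposition \ref{arcs}(b), $\Psi$
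restricts to a local isomorphism on $T^*_{S_y}V^\circ\times\cA(\cO)$. So its
fibres are $N$-dimensional, and they project to slices in $T^*V^\circ$
transverse to $\Lambda_y$. Consequently, for $(\epsilon,U)$ near $(0,U^0)$,
the fibre $\Psi^{-1}(U)$ meets $\overline{Z_\epsilon}\times\cA(\cO)$ in
$m(y,w)$ points near $H^0$, counted with multiplicity. These points tend to
$H^0$ as $(\epsilon,U)\to(0,U^0)$.

Fix a small $\epsilon\ne0$. Call a point $H\in Z_\epsilon\times\cA(\cO)$
near $H^0$ \emph{good} if
\begin{enumerate}
\item each $q_c\,a_c(H)$ is holomorphic and nonzero at each $z_j$, and
\item the product of the inner $a_c(H)$ has only simple zeros in the disc.
\end{enumerate}
Here $q_c$ is formed from $w$ and $z_j=\epsilon\zeta_j$. By Proposition
\ref{arcs}(b), condition (1) holds on a nonempty open subset of the
connected manifold $Z_\epsilon\times\cA(\cO)$. It therefore holds off a
proper analytic subset. By Lemma \ref{chart}(c) and Sard's theorem, (2) is
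achieved by adding a small general constant matrix to $H$. So the good
points are open and dense.

On $Z_\epsilon\times\cA(\cO)$ the map $\Psi$ is Fredholm of index zero. Over
the strata of $\overline{Z_\epsilon}\setminus Z_\epsilon$ it has negative
index. By the Sard--Smale theorem, it is an unramified covering of degree
$m(y,w)$ over a dense open set of $U$ near $U^0$. After shrinking this set,
all $m(y,w)$ points of each fibre are good.

Let $H$ be a good point with $\Psi(H)=U$. The function $a_c(H)$ has
$r_w(c)$ poles in the disc, and winding number $-r_y(c)$ on the circle. So
it has $d_c$ zeros if $c$ is inner, and none otherwise. This proves the
first assertion. Let $Q_c$ be the monic polynomial with these zeros. The
definition of $\Psi$ gives
\begin{equation}\label{weier}
a_c(H)=U_c\,Q_c/q_c.
\end{equation}
It follows that
\[\frac{t_{c^+}}{t_c}=-\frac1{R_c(U)}\prod_j(z-z_j)^{\mu_{cj}}
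\prod_{c'\ne c}Q_{c'}^{\beta_{cc'}}.\]
Since $H$ is holomorphic at the roots of $Q_c$, Lemma \ref{chart}(b) shows
that $(Q_c)$ is a simple solution of \eqref{bethe}. Its roots tend to $0$ as
$(\epsilon,U)\to(0,U^0)$.

Conversely, take a simple solution with roots in a small disc $\Delta$, and
define $H$ by \eqref{weier}. Then $H$ is near $H^0$. By Lemma
\ref{chart}(b) it has poles only at the $z_j$. By Proposition \ref{arcs}(a)
it lies in $Z_\epsilon\times\cA(\cO)$, and $\Psi(H)=U$. So $m(y,w)$ is the
number of these solutions for a dense open set of $U$. Theorem
\ref{countthm} completes the proof.
\end{proof}

\begin{rem}
If all $d_c\le1$ there is only one $\lambda$, and the formula has no signs.
In general there is cancellation, and the number of trees grows quickly with
$\sum d_c$. We make no claim that the formula is efficient.
\end{rem}

\section{Schubert varieties}\label{schubert}

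Microlocal multiplicities are unchanged by smooth pullback and by closed
embeddings of smooth varieties. This lets us transfer Theorem \ref{mainthm}
to other stratifications.

Take the symmetric case with $n=2k$. Let $Y\subset V^\circ$ be the locus
where the upper left $k\times k$ block vanishes. The upper right block
defines a smooth surjection $Y\to GL_k$. For a permutation $\sigma$ of
$\{1,\dots,k\}$, let $\tilde\sigma$ be the involution exchanging $i$ and
$k+\sigma(i)$. The orbits in $Y$ are the $S_{\tilde\sigma}$, and they are
the inverse images of the opposite Bruhat cells. Let $X^\sigma$ be the
corresponding Schubert variety, whose codimension is the length
$l(\sigma)$. Corollary \ref{maincor} gives the following.

\begin{cor}
The multiplicity of the conormal variety of $X^\tau$ in the characteristic
cycle of the intersection cohomology sheaf of $X^\sigma$ is
\[\sum_{\sigma\le\rho\le\tau}(-1)^{l(\rho)-l(\sigma)}
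P_{w_0\rho,\,w_0\sigma}(1)\,m(\tilde\tau,\tilde\rho),\]
where $P$ denotes the Kazhdan--Lusztig polynomial.
\end{cor}

The Lagrangian Grassmannian of $\C^{2k}$ is covered as well. Its opposite
big cell is the space of all symmetric $k\times k$ matrices. This cell meets
every Schubert cell, in a set stable under triangular congruence. It is the
image of $V^\circ$ under the smooth map which takes the upper left block, so
Corollary \ref{maincor} applies.

As an illustration we take the quadric cone, the simplest of the examples of
Boe and Fu discussed in \cite{Br}. Let $n=4$, $w=(23)$ and $y=(13)(24)$. The
arcs of $w$ are $11,23,44$. We have $d_c=1$ for $c=11,12,22,23,33$, and
$d_{13}=0$. Numbering the parts in this order, we get
\begin{gather*}
u_1=\frac{(x_1-x_3)(x_1-z_1)}{(x_1-x_2)^2},\qquad
u_2=\frac{(x_2-x_1)(x_2-x_4)}{(x_2-x_3)(x_2-z_2)},\\
u_3=\frac{(x_3-x_2)^2(x_3-x_5)}{(x_3-x_1)(x_3-x_4)^2},\qquad
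u_4=\frac{(x_4-x_3)(x_4-z_2)}{(x_4-x_2)(x_4-x_5)},\\
u_5=\frac{(x_5-x_4)^2}{(x_5-x_3)(x_5-z_3)}.
\end{gather*}
Consider the tree with root $o$ and branches $(((\hat1,1),2),3)$,
$((\hat2,4),5)$ and $\hat3$. Let $h_p$ be the value of $h$ at the parent of
$p$. The system \eqref{linear} reads
\begin{gather*}
h_1-2h_2+h_3=s,\qquad h_2-h_3=s^2,\qquad h_3-1=s^3,\\
h_4-h_5=s^4,\qquad 2h_5-2=s^5.
\end{gather*}
So the tree is admissible, and contributes $2$.

This accounts for all of $m(y,w)$. In a normal slice to $S_y$, the orbit
$S_w$ is the cone of singular symmetric $2\times2$ matrices with two rulings
removed. Its complex link has Euler characteristic $-2$. The intersection
cohomology sheaf of the cone is constant, and each ruling has multiplicity
$1$. So the vertex appears with multiplicity $2-1-1+1=1$, in agreement with
\cite{BF}.

\section{Real and $p$-adic groups}

The complexified maximal compact subgroups of $GL_n(\R)$ and
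$GL_{n/2}({\mathbb H})$ are $O_n$ and $Sp_n$. Localization attaches to an
irreducible Harish-Chandra module a twisted $K$-equivariant perverse sheaf
on the flag variety. Its pullback to $GL_n$ is untwisted, and descends to a
perverse sheaf on $V^\circ$ which is constructible along the orbits. The
numbers $\chi_w$ are computed by the Kazhdan--Lusztig--Vogan algorithm
\cite{LV,V1}. So Corollary \ref{maincor} gives the characteristic cycle of
every irreducible Harish-Chandra module for these groups.

For $p$-adic groups we need one more reduction. Let $E=\bigoplus E_i$ be a
vector space graded by $\Z$ or by $\Z+\frac12$. Suppose it has a
nondegenerate symmetric or skew form pairing $E_i$ with $E_{-i}$. Let $G_0$
be the group of graded isometries, and $\mathfrak g_1$ the space of
skew-adjoint operators of degree one. Multiply the form on
$E_i\times E_{-i}$ by $(-1)^{\lfloor i\rfloor}$. The new form
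$\langle\ ,\ \rangle$ is again symmetric or skew, and $\mathfrak g_1$
becomes the space of self-adjoint operators of degree one.

Choose a homogeneous basis in order of increasing degree, and let
$P\supset B$ be the block upper triangular group. For $x\in\mathfrak g_1$
define $g_x\in V^\circ$ by
\[g_x(u,v)=\langle u,(1+x)v\rangle.\]
This is a form of the symmetric Zelevinsky map of Kinser, Lanini and
Rajchgot \cite{KLR}. We may assume $\dim E\ge3$, by adding a hyperbolic
plane in two distant degrees. For a $G_0$-orbit $C$, let $\tilde C$ be the
$P$-orbit containing the $g_x$ with $x\in C$.

\begin{thm}\label{padic}
Let $\mb P$ be a $G_0$-equivariant perverse sheaf on $\mathfrak g_1$. Let
$C'$ be an orbit, and let $S_y$ be the dense $B$-orbit in $\tilde C'$. The
multiplicity of the conormal variety of $C'$ in $CC(\mb P)$ is
\[\sum_C(-1)^{\dim C}\chi_C(\mb P)
\sum_{S_w\subset\tilde C}(-1)^{\dim\tilde C-\dim S_w}\,m(y,w).\]
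\end{thm}

\begin{proof}
Say that the block $E_i\times E_j$ of a form has level $i+j$. Let
$Y\subset V^\circ$ be the smooth $P$-stable locus where the blocks of level
less than $-1$ vanish. We claim that the action map
$P\times\mathfrak g_1\to Y$ is smooth. Varying $x$ gives all tangent vectors
of level $-1$. An element of degree $-k\le0$ in the Lie algebra of $P$ moves
$g_x$ in levels $k$ and $k-1$, and the component of level $k$ is arbitrary.
The claim follows by induction on $k$.

For $i+j\ge-1$, the rank of $g_x$ on $E_{\le i}\times E_{\le j}$ is
\[\sum_{-i\le k\le j}\dim E_k
+\operatorname{rank}\bigl(x^{i+j+2}\colon E_{-i-1}\to E_{j+1}\bigr).\]
So the $P$-orbit of $g_x$ determines the graded Jordan type of $x$. This in
turn determines the $G_0$-orbit of $x$ \cite{DW}. Hence the inverse image of
$\tilde C$ is $P\times C$. The multiplicities for $(C',C)$ and
$(\tilde C',\tilde C)$ therefore agree, and we decompose $\tilde C$ into
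$B$-orbits.
\end{proof}

Now let $G$ be a quasi-split symplectic, odd special orthogonal, unitary or
general linear group over a $p$-adic field. The Langlands parameters with a
given infinitesimal parameter are the orbits in a Vogan variety. Irreducible
representations of the pure inner forms of $G$ correspond to simple
equivariant perverse sheaves. A representation lies in the ABV-packet of an
orbit $C'$ exactly when the conormal variety of $C'$ occurs in the
characteristic cycle of its sheaf \cite{V2,CFMMX}.

Group the irreducible constituents of the infinitesimal parameter into
classes under twisting by integral powers of the norm. This writes the Vogan
variety, with its orbits, as a product. A class stable under duality (or
conjugate duality, for unitary groups) gives a space $\mathfrak g_1$ as
above. The other factors are spaces of all degree one operators on a graded
space $E'$. These are also of the form $\mathfrak g_1$: put $E'$ in negative
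integral degrees and take $E=E'\oplus(E')^*$.

The multiplicities for a product of orbits are the products of the
multiplicities for the factors. The numbers $\chi_C(\mb P)$ for simple
$\mb P$ are given by Lusztig's combinatorial algorithm \cite{Lu}. So Theorems
\ref{mainthm} and \ref{padic} determine the ABV-packet of every Langlands
parameter of $G$, of Arthur type or not, together with its multiplicities.
For even special orthogonal groups the same argument gives the packets only
up to the outer automorphism.

\end{document}
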